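\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\St}{{\mathcal S}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\e}{\varepsilon}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ls}{\mathrm{ls}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\begin{document}

\title[Metastability for Dyson Brownian motion]{Metastability for the eigenvalues of a Hermitian Brownian motion in a non-convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
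We determine the exponential order of the spectral gap, the logarithmic Sobolev constant and the mixing time of Dyson Brownian motion in a general confining potential. We also show that the spectral measure has a deterministic limit on every exponential time scale, and we characterise this limit. As a consequence, we obtain a necessary and sufficient condition for the free Fokker--Planck equation to converge to equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_N$ be Dyson's Hermitian Brownian motion \cite{Dy}, normalised by $\E|H_N(t)_{kl}|^2=t/N$. In a potential $V$ it becomes the matrix diffusion $dA=dH_N-\frac12V'(A)dt$. The eigenvalues $\lambda_1\le\dots\le\lambda_N$ of $A$ solve, with $\beta=2$, the system
\begin{equation}\label{sde}
d\lambda_i=\frac{dB_i}{\sqrt\kappa}+\frac1N\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}-\frac12V'(\lambda_i)\,dt,\qquad \kappa:=\frac{\beta N}2,
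\end{equation}
where the $B_i$ are independent real Brownian motions. Throughout the paper we assume that
\[
\beta\ge1,\qquad V\in C^2(\R),\qquad \liminf_{|x|\to\infty}V''(x)>0 .
\]
Then \eqref{sde} has a unique strong solution, which lives in $W_N=\{x_1<\dots<x_N\}$ at positive times \cite{RS,CL,LLX}. It is reversible, with invariant law and Dirichlet form
\[
\pi(dx)=\frac{\mathbf 1_{W_N}(x)}{Z_N}\prod_{i<j}(x_j-x_i)^\beta\, e^{-\kappa\sum_iV(x_i)}dx,\qquad \D(f)=\frac1{2\kappa}\int|\nabla f|^2d\pi .
\]
We write $\mu_x=\frac1N\sum_i\delta_{x_i}$ and $\mu_N(t)=\mu_{\lambda(t)}$.

The large deviations under $\pi$ are well understood. Set
\begin{gather*}
\mathcal E_V(\mu)=\int Vd\mu-\iint\log|x-y|\,d\mu(x)d\mu(y),\\
U_\mu(x)=V(x)-2\int\log|x-y|\,d\mu(y).
\end{gather*}
For any continuous potential growing at least linearly, $(\kappa N)^{-1}\log Z_N\to-\min\mathcal E_V$, and $\mu_x$ satisfies a large deviation principle (LDP) at speed $\kappa N$ with good rate function $\mathcal E_V-\min\mathcal E_V$; see \cite{BAG} and \cite[Th.~2.6.1]{AGZ}. The minimiser $\mu_V$ has compact support. It is characterised by the fact that the effective potential $U_V:=U_{\mu_V}$ is minimal on this support \cite{ST}. A single eigenvalue deviates at speed $N$: placing it at $x$ costs $\kappa(U_V(x)-\min U_V)$ \cite{BDG,BG}. We refer to \cite{CDG,GHR} for recent static results on other ensembles.

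Donati-Martin and Ma\"\i da \cite{DM} proved a dynamical version of the last statement when $V=0$. The path of the largest eigenvalue satisfies the LDP of a single particle with small noise, moving in the field of the others. For a diffusion in fixed dimension, such a principle is the starting point of the theory of metastability, which gives the lifetimes of local minima and the order of the spectral gap \cite{FW,HKS}. Our aim is to build this theory for \eqref{sde}.

On bounded time intervals the following law of large numbers is known \cite{LLX}; see also \cite{RS,CL,BO}. Suppose that
\begin{equation}\label{init}
\lambda(0)\text{ is deterministic},\qquad \sup_{N,i}|\lambda_i(0)|<\infty,\qquad \mu_N(0)\to\mu_0\text{ weakly}.
\end{equation}
Then $\mu_N(t)$ converges in probability, locally uniformly in $t$, to a continuous path $(\mu_t)$ which depends only on $\mu_0$. This path solves the free Fokker--Planck equation $\frac d{dt}\int fd\mu_t=\frac12\Sigma(\mu_t,f')$, where
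\[
\Sigma(\mu,\phi)=\iint\frac{\phi(x)-\phi(y)}{x-y}\,d\mu(x)d\mu(y)-\int V'\phi\,d\mu .
\]

For uniformly convex $V$, the spectral gap is bounded below independently of $N$ \cite{ChL}. Precise results on mixing and on approximation uniformly in time are also available in convex settings \cite{BCL,GLM}. Much less is known without convexity. Biane and Speicher \cite{BS} observed that $\mu_t$ may fail to converge to $\mu_V$, because mass cannot leave a deep well, so that the limits in $N$ and $t$ do not commute. Donati-Martin, Groux and Ma\"\i da \cite{DGM} proved convergence for $V=x^4/4+cx^2/2$ with $-2\le c<0$. At finite $N$, perturbing the convex case only bounds the gap from below by $e^{-CN^2}$. In physics, effects of order $e^{-CN}$ have long been attributed to the tunnelling of single eigenvalues \cite{Da}. To our knowledge, neither the order of the gap nor the behaviour at exponential times had been established.

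Let $\gap_N$ and $\ls_N$ be the largest constants such that, for all $f$,
\[
\gap_N\Var_\pi(f)\le\D(f),\qquad \ls_N\Ent_\pi(f^2)\le2\D(f).
\]
Let $t_N(R)$ be the first time at which the law of $\lambda(t)$ is within $1/4$ of $\pi$ in total variation, for every starting point in $[-R,R]^N$. The relevant constant is the critical depth of the effective potential,
\[
\Delta=\sup_{x\le w\le y}\Big(U_V(w)-\max\big(U_V(x),U_V(y)\big)\Big)\in[0,\infty).
\]

\begin{theorem}\label{main}
For every large enough $R$,
\[
\lim_{N\to\infty}\frac1\kappa\log\frac1{\gap_N}=\lim_{N\to\infty}\frac1\kappa\log\frac1{\ls_N}=\lim_{N\to\infty}\frac1\kappa\log t_N(R)=\Delta .
\]
\end{theorem}

We next describe the way to equilibrium. A compactly supported probability measure $\mu$ is \emph{stationary} if $\Sigma(\mu,\phi)=0$ for all $\phi\in C_c^\infty(\R)$. For $s\ge0$, a stationary measure is \emph{$s$-stable} if
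\[
x\in\supp\mu\ \text{ and }\ U_\mu(y)<U_\mu(x)\quad\Longrightarrow\quad\max_{[x,y]}U_\mu\ge U_\mu(x)+s .
\]
Here $[x,y]$ is the segment between $x$ and $y$, in either order. Every stationary measure is $0$-stable, and $\mu_V$ is $s$-stable for all $s$. A \emph{relaxation curve} is a weakly continuous path $(\nu_s)_{s\ge0}$ of measures supported in a fixed compact set, with the following two properties.
\begin{itemize}
\item[(R1)] For each $s$, the measure $\nu_s$ is $s$-stable.
\item[(R2)] Let $s>0$, and let $[z,w]$ be a segment disjoint from $\supp\nu_s$ with $U_{\nu_s}(w)>U_{\nu_s}(z)+s$. If $\Lambda$ is the half-line with endpoint $w$ which contains $z$, then $\nu_{s'}(\Lambda)\ge\nu_s(\Lambda)$ for all $s'>s$ close enough to $s$.
\end{itemize}
In words, no barrier lower than $s$ holds mass back, and no barrier higher than $s$ is crossed. We write $F_\mu$ for the distribution function of $\mu$, and $d(\mu,\nu)=\|F_\mu-F_\nu\|_\infty$.

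\begin{theorem}\label{aging}
Every stationary measure is the starting point of exactly one relaxation curve, and this curve equals $\mu_V$ for $s\ge\Delta$.

Under \eqref{init}, $\mu_t$ converges as $t\to\infty$ to a stationary measure $\mu_\infty$. Let $(\nu_s)$ be the relaxation curve with $\nu_0=\mu_\infty$. Then, for any $S>0$ and any sequence $T_N\to\infty$,
\[
\sup_{T_N\le t\le e^{\kappa S}}d\big(\mu_N(t),\nu_{\kappa^{-1}\log t}\big)\xrightarrow[N\to\infty]{}0\qquad\text{in probability}.
\]
\end{theorem}

\begin{corollary}\label{cor}
We have $\mu_t\to\mu_V$ for every compactly supported $\mu_0$ if and only if $\Delta=0$. Moreover, if $\mu_0$ is stationary, then $\mu_N(e^{\kappa s})$ converges to $\mu_0$ in probability if and only if $\mu_0$ is $s$-stable.
\end{corollary}

For polynomial potentials the case $\Delta=0$ can be made more precise. If the support of $\mu_V$ is an interval $[a,b]$, its density is $\frac1{2\pi}M(x)\sqrt{(b-x)(x-a)}$ for a polynomial $M$ \cite{J}. We will see that $\Delta=0$ exactly when the support is an interval and $M\ge0$ on $\R$.

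\begin{theorem}\label{fast}
Let $V$ be a polynomial of degree at least $4$. Suppose that $\supp\mu_V$ is an interval and that $M>0$ on $\R$. Then $\liminf_N\gap_N>0$, and $t_N(R)=O(\log N)$ for every $R$.
\end{theorem}

\begin{remark}\upshape
\begin{enumerate}
\item Theorems \ref{main} and \ref{aging} require no regularity of $\mu_V$. Its support may have infinitely many components, its edges may be critical, and several barriers may have the same height.
\item For $V=x^4/4+cx^2/2$, the gap is bounded below if $c>-2$. If $c\le-2$, then $\Delta=\frac12\int_2^{|c|}\sqrt{z^2-4}\,dz$. Corollary \ref{cor} thus recovers the convergence proved in \cite{DGM}, and shows that it fails for every $c<-2$.
\item We do not compute the subexponential factors in Theorem \ref{main}. In particular, when $M\ge0$ has a real zero we only obtain $\gap_N=e^{o(N)}$.
\end{enumerate}
\end{remark}

The main obstacle is that the dimension and the inverse temperature are both of order $N$. Entropy is therefore as large as the barriers that we want to measure. We deal with it by cutting the line into cells of length about $N^{-2/3}$. There are only $e^{o(N)}$ ways to fill these cells, and once they are filled the measure is log-concave up to a factor $e^{o(N)}$. The path method of Holley and Stroock \cite{HS} then applies to the occupation numbers.

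The second idea is to compare two configurations after shifting their labels. Exchanging particles between them leaves the potential energy unchanged, whatever $V$ is, and it can be done so as to lower the interaction energy. This reduces every barrier to a barrier at equilibrium, which explains why only $U_V$ appears in Theorem \ref{main}. The inequality that we obtain is a form of the $\mathrm L^\natural$-convexity of \cite{Mu}. The same shift gives a dynamical comparison, in the spirit of \cite[Section 4.3]{DM}. It also gives a maximum principle for distribution functions, related to the spectral dominance of \cite{BDLL}.

Section \ref{sec:comp} contains a priori estimates. Section \ref{sec:stat} studies stationary measures and proves that relaxation curves are unique. The two bounds in Theorem \ref{main} are proved in Sections \ref{sec:lower} and \ref{sec:upper}. Theorem \ref{aging} and Corollary \ref{cor} are proved in Section \ref{sec:aging}, and polynomial potentials are treated in Section \ref{sec:poly}. We fix $K>0$ with $V''\ge-K$. Constants $C$ never depend on $N$. The words ``by symmetry'' refer to the reflection $x\mapsto-x$, which preserves our assumptions.

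\section{Comparison and confinement}\label{sec:comp}

We first check that the particles stay bounded for exponentially long times. Let $\tau_R$ be the first time at which some $\lambda_i$ leaves $[-R,R]$.

\begin{proposition}\label{conf}
For all $R_0,S>0$ there is $R$ such that $\pi(\max_i|x_i|>R)\le e^{-\kappa S}$ for large $N$, and $\PP(\tau_R\le e^{\kappa S})\to0$ uniformly over $\lambda(0)\in[-R_0,R_0]^N$.
\end{proposition}

We will use \emph{auxiliary systems} of $n\le N$ particles,
\[
dY_i=\frac{dB_i}{\sqrt\kappa}+\frac1N\sum_{j\ne i}\frac{dt}{Y_i-Y_j}-\frac12V_i'(Y_i)\,dt,\qquad 1\le i\le n,
\]
where each $V_i-V$ is Lipschitz. By Girsanov's theorem, such a system has a weak solution without collisions. It is reversible for the finite measure $\varpi$ on $W_n$ with density $\prod_{i<j}(y_j-y_i)^\beta e^{-\kappa\sum V_i(y_i)}$. To couple it with \eqref{sde}, we construct $Y$ first and then solve \eqref{sde} strongly, using the Brownian motions of $Y$ for the labels that we wish to compare.

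\begin{lemma}\label{comp}
Let $X,Y$ be continuous processes, in $W_n$ at positive times, such that
\[
dX_i=\frac{dB_i}{\sqrt\kappa}+\frac1N\sum_{j\ne i}\frac{dt}{X_i-X_j}+\alpha_i^X\,dt,
\]
and likewise for $Y$ with the same $B_i$ and drifts $\alpha_i^Y$. Suppose that, until a time $\tau$, we have $\alpha_i^X-\alpha_i^Y\le C(X_i-Y_i)$ whenever $X_i>Y_i$. If $X(0)\le Y(0)$ coordinatewise, then $X\le Y$ until $\tau$.
\end{lemma}

\noindent{\bf Proof:} The differences $D_i=X_i-Y_i$ are locally absolutely continuous. The interaction contributes
\[
\frac1N\sum_{j\ne i}\frac{D_j-D_i}{(X_i-X_j)(Y_i-Y_j)}
\]
to $D_i'$, and this is nonpositive when $D_i$ is maximal. Gronwall's lemma then applies to $\max_iD_i^+$. \hfill$\Box$

\begin{lemma}\label{exit}
Let $\OO=\{y\in W_n:\ l_i<y_i<r_i\text{ for all }i\}$, where the endpoints may be infinite. Let $\vartheta$ be the probability, under $\varpi(\cdot|\OO)$, that some $y_i$ is within $1/N$ of $l_i$ or $r_i$. Started from $\varpi(\cdot|\OO)$, the auxiliary system leaves $\OO$ before time $T$ with probability at most $\vartheta(1+NT)$.
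\end{lemma}

\noindent{\bf Proof:} On $\OO$, let $g=1\wedge N\min_i\min(y_i-l_i,r_i-y_i)$. Let $P_t^\OO$ be the killed semigroup, acting on $L^2(\OO,\varpi)$. By positivity and the spectral theorem,
\[
\langle1,P_T^\OO1\rangle\ge\langle g,P_T^\OO g\rangle\ge\|g\|^2-\frac T{2\kappa}\int|\nabla g|^2d\varpi\ge\varpi(\OO)\big(1-\vartheta-\vartheta NT\big).
\]
\hfill$\Box$\smallskip

\noindent{\bf Proof of Proposition \ref{conf}:} We have $\log|x-v|\le\log(1+|x|)+\log(1+|v|)$ and $\int_0^1\log|u-v|du\ge\log(1+|v|)-C$. Consider the conditional law of one unlabelled particle, given the others. Bounding its normalising constant from below by Jensen's inequality on $[0,1]$, we see that its density is at most
\begin{equation}\label{tail}
\exp\big(-\kappa[V(x)-2\log(1+|x|)-C]\big).
\end{equation}
This gives the static bound.

By Lemma \ref{exit}, there is then $A$ such that the stationary solution $Z$ of \eqref{sde} stays in $[-A,A]^N$ until time $e^{\kappa S}$, with probability tending to one. Choose $b\ge R_0+A$ so large that $V'(b+z)\ge V'(z)$ for $|z|\le A$. On this event, Lemma \ref{comp} gives $\lambda_i\le b+Z_i\le b+A$. The lower bound follows by symmetry. \hfill$\Box$\smallskip

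We also need a smoothing estimate for the transition kernel $P_t$ of \eqref{sde}. We write $\Ent(\cdot|\cdot)$ for relative entropy.

\begin{lemma}\label{smooth}
We have $\Ent(P_1(x,\cdot)|P_1(y,\cdot))\le CN|x-y|^2$. Consequently, for $x\in[-R,R]^N$, $\Ent(P_1(x,\cdot)|\pi)\le C(R)N^2$.
\end{lemma}

\noindent{\bf Proof:} This is Wang's log-Harnack inequality \cite{Wa}. The drift $\mathbf b$ of \eqref{sde} satisfies $(\mathbf b(x)-\mathbf b(y))\cdot(x-y)\le\frac K2|x-y|^2$. Add to the solution started at $y$ a drift of norm $C|x-y|$, directed towards the solution started at $x$. The two meet before time $1$, and Girsanov's theorem gives the first bound. The second follows by convexity of the entropy, after integrating in $y$ against $\pi$ and using \eqref{tail}. \hfill$\Box$

\section{Some properties of the stationary measures}\label{sec:stat}

In this section we identify $\Delta$ as the threshold for stability, and we prove that relaxation curves are unique. Let $\St_R^s$ be the set of $s$-stable measures supported in $[-R,R]$, and let $\St_R=\St_R^0$. The first lemma adapts a classical computation for equilibrium measures \cite{DKM}.

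\begin{lemma}\label{reg}
A stationary measure $\mu$ has a continuous density $\rho_\mu$. The function $U_\mu$ is $C^1$, and $U_\mu'=0$ on $\supp\mu$. Moreover, for fixed $R$:
\begin{itemize}
\item[(i)] the densities of the measures in $\St_R$ are uniformly bounded;
\item[(ii)] for each $\gamma>0$ there is $r>0$ such that, for all $\mu\in\St_R$, we have $|U_\mu'|\le\gamma/2$ within distance $r$ of $\supp\mu$;
\item[(iii)] the set $\{(s,\mu):\mu\in\St_R^s\}$ is closed for the weak topology.
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} Let $G_\mu(z)=\int\frac{d\mu(y)}{z-y}$ for $z=x+i\eta$ with $\eta>0$. Stationarity, tested with $\phi(y)=1/(z-y)$, gives
\[
\Big(\frac{V'(x)}2-G_\mu(z)\Big)^2=\frac{V'(x)^2}4-\int\frac{V'(x)-V'(y)}{z-y}\,d\mu(y)=:Q_\mu(z).
\]
The right-hand side is bounded for bounded $x$, uniformly over $\St_R$. This proves (i). By dominated convergence, $Q_\mu$ extends continuously to $\R$, where it is real. Hence so does its continuous square root $V'/2-G_\mu$.

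It follows that $\rho_\mu$ is continuous, that $U_\mu$ is $C^1$, and that $(\frac12U_\mu'+i\pi\rho_\mu)^2=Q_\mu$ on $\R$. Thus $U_\mu'\rho_\mu=0$ and $|U_\mu'|=2\sqrt{Q_\mu^+}$. The functions $Q_\mu$, $\mu\in\St_R$, are equicontinuous on compact subsets of $\R$, which gives (ii).

Finally, $\Sigma(\cdot,\phi)$ is weakly continuous. By (i), weak convergence in $\St_R$ implies convergence for $d$ and local uniform convergence of $U_\mu$. Every point of the limiting support is a limit of points of the supports, so stability passes to the limit. \hfill$\Box$\smallskip

The next lemma is the maximum principle.

\begin{lemma}\label{maxp}
Let $\mu,\nu$ be stationary, with $m=\max(F_\mu-F_\nu)>0$. Let $[x,y]$, $x\le y$, be a connected component of the set where this maximum is attained. Then $x<y$, $x\in\supp\mu$ and $y\in\supp\nu$. The interval $(x,y)$ meets neither support, and $U_\mu'<U_\nu'$ on $[x,y]$.
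\end{lemma}

\noindent{\bf Proof:} Put $D=F_\mu-F_\nu$, which is $C^1$ and compactly supported. Integration by parts gives
\[
G_\mu(z)-G_\nu(z)=\int\frac{m-D(v)}{(z-v)^2}\,dv .
\]
Take $z=u+i\eta$ with $D(u)=m$, and let $\eta\to0$. Since $m-D(v)=o(|v-u|)$, the region $|v-u|<\eta$ contributes $o(1)$. Elsewhere the real part of the integrand is nonnegative. Fatou's lemma gives
\[
U_\nu'(u)-U_\mu'(u)\ge2\int\frac{m-D(v)}{(u-v)^2}\,dv>0 .
\]
In particular, no maximum point lies in both supports. As $\mu=\nu$ on $(x,y)$, both measures vanish there.

If $x\notin\supp\mu$, then $D$ is nonincreasing near $x$, so it equals $m$ just to the left of $x$. This is impossible. In the same way $y\in\supp\nu$, and therefore $x<y$. \hfill$\Box$

\begin{proposition}\label{threshold}
Let $s\ge0$. There is an $s$-stable measure other than $\mu_V$ if and only if $s<\Delta$. In that case it can be taken with support in a compact set independent of $s$.
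\end{proposition}

\noindent{\bf Proof:} Let $\mu\ne\mu_V$ be $s$-stable. By symmetry we may apply Lemma \ref{maxp} with $\nu=\mu_V$. The point $y$ minimises $U_V$, and $U_\mu-U_V$ is strictly decreasing on $[x,y]$. Hence $U_\mu(y)<U_\mu(x)$. If $s>0$, stability provides $w\in(x,y)$ such that
\[
s\le U_\mu(w)-U_\mu(x)<U_V(w)-U_V(x)\le\Delta .
\]
If $s=0$, then $U_V'(x)>U_\mu'(x)=0$ shows that $\Delta>0$.

Conversely, let $s<\Delta$ and put $U=U_V-\min U_V$. Since $U$ is monotone near $\pm\infty$, the supremum defining $\Delta$ is attained at some $w$. By symmetry we may assume that $\supp\mu_V$ meets $(-\infty,w)$. Then $U(w)=u+\Delta$, where $u=\min_{[w,\infty)}U$. Choose a segment $J$ around $w$ on which $U>u+s$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on the left of $J$ and to $1$ on its right.

Let $\mu^\theta$ be the equilibrium measure of $V-\theta\chi$, and let $U^\theta$ be its effective potential, normalised to have minimum $0$. The characterisation of equilibrium measures shows that $\mu^u=\mu_V$ and $U^u=U-u\chi$, and that $\mu^\theta\ne\mu_V$ for $\theta>u$. The principle of domination \cite[Th.~II.3.2]{ST} gives $\|U^\theta-U^u\|_\infty\le2|\theta-u|$.

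For $\theta>u$ close to $u$, we therefore have $U^\theta>s$ on $J$. The support of $\mu^\theta$ avoids $J$ and lies in $\{U\le u+1\}$. As $\chi'=0$ on this support, $\mu^\theta$ is stationary for $V$. On each side of $J$, the function $U_{\mu^\theta}-U^\theta$ is constant. So, to go from a point of the support to a point where $U_{\mu^\theta}$ is lower, one has to reach $J$, and this requires climbing more than $s$. Thus $\mu^\theta$ is $s$-stable. \hfill$\Box$

\begin{proposition}\label{unique}
If $\nu^1,\nu^2$ are relaxation curves, then $d(\nu_s^1,\nu_s^2)$ is nonincreasing in $s$.
\end{proposition}

\noindent{\bf Proof:} Write $F_s^j$ and $U_s^j$ for the functions associated with $\nu_s^j$. The function $m(s)=\max(F_s^1-F_s^2)$ is continuous and nonnegative, and it is enough to show that it is nonincreasing. If it is not, there are $s>0$ and $s_n\downarrow s$ such that $m(s_n)>m(s)>0$.

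Let $[x_n,y_n]$ be given by Lemma \ref{maxp} at time $s_n$. Since $U^1-U^2$ is strictly decreasing there, either $U_{s_n}^1(y_n)<U_{s_n}^1(x_n)$ or $U_{s_n}^2(x_n)<U_{s_n}^2(y_n)$. By (R1), one of the two potentials oscillates by at least $s$ on $[x_n,y_n]$. Along a subsequence, we thus have $x_n\to x$ and $y_n\to y$ with $x<y$.

The function $F_s^1-F_s^2$ is maximal on $[x,y]$. By Lemma \ref{maxp}, the interval $(x,y)$ meets neither support at time $s$, and $U_s^1-U_s^2$ is strictly decreasing on it. Exchanging the curves and reflecting if necessary, we may assume that $U_s^1(y)<U_s^1(x)$.

For large $n$, the same strict inequality holds at time $s_n$ with $x_n,y_n$. So (R1) gives $w_n\in[x_n,y_n]$ with $U_{s_n}^1(w_n)\ge U_{s_n}^1(x_n)+s_n$. A limit point $w$ satisfies $U_s^1(w)\ge U_s^1(x)+s$. Hence $x<w<y$ and
\[
U_s^1(w)>U_s^1(y)+s,\qquad U_s^2(w)>U_s^2(x)+s .
\]
Apply (R2) to $\nu^1$ with $z$ slightly less than $y$, and to $\nu^2$ with $z$ slightly greater than $x$. For large $n$ we get $F_{s_n}^1(w)\le F_s^1(w)$ and $F_{s_n}^2(w)\ge F_s^2(w)$. Since $w\in[x_n,y_n]$, this yields $m(s_n)\le m(s)$, a contradiction. \hfill$\Box$

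\section{The lower bound}\label{sec:lower}

The goal of this section is the following estimate.

\begin{proposition}\label{lower}
We have $\gap_N\ge\ls_N\ge e^{-\kappa\Delta-o(N)}$.
\end{proposition}

\subsection{Coarse graining}

Fix $R\ge3$ large. We require that $V''\ge c>0$ and $\operatorname{sgn}(x)V'(x)\ge3$ for $|x|\ge R-1$, and that $\pi(\max_i|x_i|>R-3)\le e^{-N}$ for large $N$. Put $L=\lceil N^{2/3}\rceil$ and $\delta=2R/L$. Cut $[-R,R)$ into cells $I_1,\dots,I_L$ of length $\delta$, with centres $z_1,\dots,z_L$. Add the outer cells $I_0=(-\infty,-R)$ and $I_{L+1}=[R,\infty)$.

A \emph{state} is a sequence of integers $0\le a_1\le\dots\le a_N\le L+1$. It is \emph{inner} if it uses no outer cell. We set
\[
C_a=\{x\in W_N:\ x_i\in I_{a_i}\text{ for all }i\},\quad p(a)=\pi(C_a),\quad |a-b|^2=\delta^2\sum_i(a_i-b_i)^2,
\]
and we write $f_a$ for the mean of $f$ under $\pi(\cdot|C_a)$. The number of states is at most $(N+1)^{L+2}=e^{o(N)}$.

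\begin{lemma}\label{local}
Uniformly in $f$ and in the states $a,b$ with $|a-b|\le1$,
\begin{align}
p(a)\big(\Var_{\pi(\cdot|C_a)}(f)+\Ent_{\pi(\cdot|C_a)}(f^2)\big)&\le e^{o(N)}\D(f),\label{in}\\
\min(p(a),p(b))\,(f_a-f_b)^2&\le e^{CN|a-b|^2+o(N)}\D(f).\label{across}
\end{align}
\end{lemma}

\noindent{\bf Proof:} Let $J_i$ be the convex hull of $I_{a_i}\cup I_{b_i}$. It contains at most one outer cell. Choose $e_i\in\overline{J_i}\cap[-R,R]$, equal to the endpoint of that outer cell if there is one. On $J_i$, put $\psi_i(x)=\frac{K+c}2(\bar x-e_i)^2$, where $\bar x$ is the projection of $x$ on $[-R,R]$. Then $(V+\psi_i)''\ge c$ on $J_i$, and
\[
0\le\kappa\sum_i\psi_i(x_i)\le CN\big(|a-b|^2+N\delta^2\big)=CN|a-b|^2+O(N^{2/3}).
\]

The set $\Omega=W_N\cap\prod_iJ_i$ is convex, and $-\log(x_j-x_i)$ is convex on it. So the probability measure on $\Omega$ proportional to $e^{-\kappa\sum\psi_i(x_i)}\pi$ is $c\kappa$-uniformly log-concave. It satisfies the Poincar\'e and logarithmic Sobolev inequalities with constants $O(1/\kappa)$ \cite{BL}. By the Holley--Stroock perturbation principle \cite[Prop.~4.2.7 and 5.1.6]{BGL}, so does $\pi(\cdot|\Omega)$, at the cost of a factor $e^{CN|a-b|^2+o(N)}$.

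Taking $a=b$ gives \eqref{in}. For \eqref{across}, note that its left-hand side is at most $2\int_\Omega(f-m)^2d\pi$ for every constant $m$. \hfill$\Box$\smallskip

We now come to the exchange of particles. By convention, a coordinate is $-\infty$ if its index is less than $1$, and $+\infty$ if its index is greater than $N$.

\begin{lemma}\label{lattice}
Let $a,b$ be states and $0\le k<N$. Put $a_i'=a_i\vee b_{i-k}$ and $b_i'=b_i\wedge a_{i+k}$. Then
\[
p(a)\,p(b)\le p(a')\,p(b').
\]
\end{lemma}

\noindent{\bf Proof:} For $x\in C_a$ and $y\in C_b$, define $x'\in C_{a'}$ and $y'\in C_{b'}$ by the same formulas. Taken together, the $2N$ positions are unchanged. So is the total potential energy.

For $k<i<j$, the gaps $x_j'-x_i'$ and $y_{j-k}'-y_{i-k}'$ have the same sum as $x_j-x_i$ and $y_{j-k}-y_{i-k}$. Each new gap is at least the smaller of the two old ones. Hence their product does not decrease. For $i\le k$ and $j>i$, we have $x_j'-x_i'\ge x_j-x_i$. For $j>N-k$ and $i<j$, we have $y_j'-y_i'\ge y_j-y_i$. This covers all pairs, so the density of $\pi$ satisfies $\pi(x)\pi(y)\le\pi(x')\pi(y')$.

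The four functions theorem \cite{AD}, \cite[Th.~2.1]{KR} states that nonnegative functions on $\R^n$ with $f_1(u)f_2(v)\le f_3(u\vee v)f_4(u\wedge v)$ satisfy $\int f_1\int f_2\le\int f_3\int f_4$. Apply it with $u=(x_i)_{i>k}$ and $v=(y_i)_{i\le N-k}$, keeping the other $2k$ coordinates fixed. Then integrate over these coordinates. \hfill$\Box$

\subsection{Moving one particle}

For an inner state $a$, put
\[
\mu_a=\frac1N\sum_j\delta_{z_{a_j}},\qquad U_a(z)=V(z)-\frac2N\sum_j\log\big(|z-z_{a_j}|+\delta\big).
\]
We call the points $z_{a_j}$ the \emph{occupied} centres.

\begin{lemma}\label{move}
Let $a=a^N$ be inner states such that $\mu_a$ converges weakly to a stationary measure $\mu$. The following hold as $N\to\infty$.
\begin{itemize}
\item[(i)] The oscillation of $U_a$ on a bounded cell is uniformly $o(1)$. If $b$ is obtained from $a$ by moving one particle from a centre $x$ to a centre $y$ and reordering, then, uniformly in $x,y$,
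\[
\log p(b)-\log p(a)\ge\kappa\big(U_a(x)-U_a(y)\big)-o(N).
\]
\item[(ii)] We have $U_a\ge U_\mu-o(1)$, uniformly on compact sets.
\item[(iii)] For $x<y$, there are $x_N\to x$ and $y_N\to y$ such that $U_a(y_N)\to U_\mu(y)$ and
\[
\max_{[x_N,y_N]}U_a\le\max\Big(\max_{[x,y]}U_\mu,\ m_N\Big)+o(1).
\]
Here $m_N$ is the maximum of $U_a$ over the occupied centres in $[x_N,y_N]$, or $-\infty$ if there are none.
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} Since $\mu$ has no atoms,
\[
\omega_N:=\sup_z\frac1N\sum_j\frac{\delta}{|z-z_{a_j}|+\delta}\longrightarrow0 .
\]
This bounds the oscillation of $U_a$ on a cell.

Let $i$ be a label with $z_{a_i}=x$, and let $I$ be the cell with centre $y$. Given $\xi\in C_a$ and $u\in I$, replace $\xi_i$ by $u$ and reorder, to obtain $\xi'\in C_b$. We have $|\xi_i-\xi_j|\le|x-z_{a_j}|+\delta$ and
\[
\frac1\delta\int_I\log|u-\xi_j|\,du\ge\log\big(|y-z_{a_j}|+\delta\big)-\frac{C\delta}{|y-z_{a_j}|+\delta}.
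\]
By Jensen's inequality, the average over $u$ of $\pi(\xi')/\pi(\xi)$ is at least
\[
\exp\big(\kappa(U_a(x)-U_a(y))-CN(\omega_N+\delta)-C\log N\big).
\]
The map $(\xi,u)\mapsto(\xi',\xi_i)$ is a piecewise permutation of the coordinates, and is at most $N$-to-one. Integrating gives (i).

For (ii), bound $\log(|\cdot|+\delta)$ by $\log(|\cdot|+r)$, use the weak convergence, and let $r\to0$.

For (iii), weak convergence shows that the integral of $U_a$ over any fixed segment tends to that of $U_\mu$. With (ii), this gives $U_a\to U_\mu$ in $L^1_{\rm loc}$. We can therefore choose a subdivision with mesh $o(1)$, and with endpoints $x_N\to x$ and $y_N\to y$, at whose points $U_a=U_\mu+o(1)$. The function $U_a-V$ is convex on any interval free of occupied centres. So its maximum over an interval of the subdivision is attained at an endpoint or at an occupied centre. Since $V$ is continuous, (iii) follows. \hfill$\Box$

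\subsection{Paths to equilibrium}

Let $a^*$ be a state which maximises $p$. Then $p(a^*)\ge e^{-o(N)}$. By our choice of $R$, all its cells lie in $[-R+2,R-2]$ for large $N$. By the LDP, $\mu_{a^*}\to\mu_V$.

By maximality and Lemma \ref{move}(i), the value of $U_{a^*}$ at an occupied centre exceeds its minimum over $[-R,R]$ by at most $o(1)$. By (ii) and (iii), this minimum tends to $\min U_V$. Applying (iii) to a cover of $[-R,R]$ by short overlapping segments, we conclude that
\begin{equation}\label{star}
\sup_{[-R,R]}|U_{a^*}-U_V|\to0,\qquad \max_iU_V(z_{a_i^*})\to\min U_V .
\end{equation}

Fix $\ell\in(0,1/2R)$. A \emph{path} is a sequence of states in which consecutive terms satisfy $|a-b|^2\le2R\ell$. We first treat the states which interlace with $a^*$.

\begin{lemma}\label{interlace}
Suppose that $a_{i-1}^*\le b_i^0\le a_i^*$ for all $i$. There is a path from $b^0$ to $a^*$, with at most $L+2$ steps, all of whose states $b$ satisfy $b^0\le b\le a^*$ and $p(b)\ge e^{-\kappa\Delta-o(N)}p(b^0)$. The error term is uniform in $b^0$.
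\end{lemma}

\noindent{\bf Proof:} Suppose first that $b_1^0=0$. The other particles lie to the right of $-R+2$. So the conditional density of the first one has logarithmic derivative at least $\kappa$ on $(-\infty,-R+1]$. Moving it to $I_1$ thus multiplies $p$ by at least $\kappa\delta\ge1$. After this step we may assume that $b^0$ is inner.

Any state $b$ with $b^0\le b\le a^*$ satisfies $d(\mu_b,\mu_{a^*})\le1/N$. The total variation of $\log(|z-\cdot|+\delta)$ on $[-R,R]$ is $O(\log N)$, so $U_b=U_V+o(1)$ by \eqref{star}. Lemma \ref{move}(i) therefore holds for all these states, uniformly, with $U_V$ in place of $U_b$.

By interlacing, $\delta\sum_i(a_i^*-b_i^0)\le2R$. So at most $2R/\ell$ labels satisfy $\delta(a_i^*-b_i^0)>\ell$. Move the corresponding particles one after the other, cell by cell, from $b_i^0$ to $a_i^*$. The order is preserved.

Consider one such move, from a centre $x$ to $y=z_{a_i^*}$. By \eqref{star}, $U_V(y)\le U_V(x)+o(1)$. Hence $U_V\le U_V(x)+\Delta+o(1)$ on $[x,y]$. During the move, $p$ therefore loses at most a factor $e^{\kappa\Delta+o(N)}$, and at the end of the move it has lost at most $e^{o(N)}$. The number of moves is bounded, so the total error is still $o(N)$.

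The state $b$ that we reach satisfies $|a^*-b|^2\le\ell\,\delta\sum_i(a_i^*-b_i)\le2R\ell$. One last step takes it to $a^*$, where $p$ is maximal. \hfill$\Box$

\begin{lemma}\label{paths}
Every state $a$ is joined to $a^*$ by a path with at most $2N(L+2)$ steps, along which $p\ge e^{-\kappa\Delta-o(N)}p(a)$. The error term is uniform in $a$.
\end{lemma}

\noindent{\bf Proof:} Suppose that $a_i\ge a_{i-k-1}^*$ for all $i$. This always holds for $k=N-1$. The state $b_i^0=a_i^*\wedge a_{i+k}$ satisfies the hypothesis of Lemma \ref{interlace}.

For a state $b$ with $b^0\le b\le a^*$, put $\hat b_i=a_i\vee b_{i-k}$. Since $b_i\wedge a_{i+k}=b_i^0$, Lemma \ref{lattice} gives
\[
\frac{p(\hat b)}{p(a)}\ge\frac{p(b)}{p(b^0)} .
\]
The map $b\mapsto\hat b$ does not increase distances, and it sends $b^0$ to $a$. So it carries the path of Lemma \ref{interlace} to a path from $a$ to the state $\tilde a_i=a_i\vee a_{i-k}^*$, along which $p\ge e^{-\kappa\Delta-o(N)}p(a)$. At the endpoint we have $p(\tilde a)\ge p(a)$ with no error term, because $a^*$ maximises $p$.

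We can thus repeat the construction for $k=N-1,\dots,0$, and the errors do not accumulate. We arrive at a state $a\ge a^*$. The symmetric construction replaces $a_i$ by $a_i\wedge a_{i+k}^*$. It preserves the inequality $a\ge a^*$ and ends at $a^*$. \hfill$\Box$\smallskip

\noindent{\bf Proof of Proposition \ref{lower}:} Apply \eqref{across} along the path of Lemma \ref{paths}. By the Cauchy--Schwarz inequality,
\[
p(a)(f_a-f_{a^*})^2\le e^{\kappa\Delta+CN\ell+o(N)}\D(f).
\]
Add \eqref{in} and sum over the $e^{o(N)}$ states. Since $\ell$ is arbitrary and $C$ does not depend on it, we obtain $\gap_N\ge e^{-\kappa\Delta-o(N)}$.

Each $C_a$ contains a cube of side $N^{-3}$ on which the particles are bounded and at least $N^{-3}$ apart. Hence $\min_ap(a)\ge e^{-CN^2\log N}$. Put $g=f-\int fd\pi$. By Rothaus' lemma \cite[Lemma 5.1.4]{BGL}, and by conditioning on the state,
\begin{align*}
\Ent_\pi(f^2)&\le\Ent_\pi(g^2)+2\Var_\pi(f)\\
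&\le\sum_ap(a)\Ent_{\pi(\cdot|C_a)}(g^2)+\Big(2+\log\frac1{\min_ap(a)}\Big)\Var_\pi(f).
\end{align*}
With \eqref{in}, this gives the bound on $\ls_N$. The inequality $\ls_N\le\gap_N$ is standard. \hfill$\Box$

\section{The upper bound}\label{sec:upper}

We now show that an $s$-stable measure traps the process for a time $e^{\kappa s}$. We will in fact gain a little in the exponent. This gain will give the continuity in $s$ of the limit in Theorem \ref{aging}.

\begin{proposition}\label{trap}
For all $R,\e>0$ there is $\eta>0$ with the following property. Let $s\ge0$ and $\mu\in\St_R^s$, and suppose that $\lambda(0)$ is deterministic with $\mu_N(0)\to\mu$. Then, with probability tending to one,
\[
d(\mu_N(t),\mu)\le\e\qquad\text{for all }t\le e^{\kappa(s+\eta)}\wedge\tau_R .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{trap}}

By symmetry it is enough to bound $F_{\mu_N(t)}-F_\mu$ from above. We may assume that $\e<1$. Put $k=\lfloor\e N/3\rfloor$ and $\gamma=\e/4R$. Take $r$ from Lemma \ref{reg}(ii), and put $\eta=\gamma r/4$. We write $U=U_\mu$.

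The $k$ leftmost particles push all the others to the right. We use this push to raise the barriers of an auxiliary system, which will stay to the left of $\lambda$ after a shift of the labels.

\smallskip\noindent\emph{Step 1: the auxiliary system.} Let $q_i\in\supp\mu$ satisfy $F_\mu(q_i)=(i-\frac12)/N$. Fix $A\ge0$ such that $U'\ge-A$ on $[-R,\infty)$, and define
\[
\tilde U_i(x)=U(x)-U(q_i)+\gamma(q_i-x)_++A(x-q_i)_+,\qquad V_i=V-U+\tilde U_i .
\]
Then $V_i-V$ is Lipschitz and $V_i'\ge V'-\gamma$. Let $l_i$ be the largest point below $q_i$ at which $\tilde U_i=s+2\eta$. The points $l_i$ are uniformly bounded, and $q_i-l_i$ is uniformly bounded away from $0$.

We claim that $\tilde U_i\ge0$ on $[l_i,\infty)$. This is clear on $[q_i-r,\infty)$. Suppose that $\tilde U_i(x)<0$ for some $x\in[l_i,q_i-r)$. Then $U(x)<U(q_i)$, and stability gives $w\in[x,q_i]$ with $U(w)\ge U(q_i)+s$. If $w\le q_i-r$, then $\tilde U_i(w)\ge s+\gamma r$. If $w>q_i-r$, the bound $|U'|\le\gamma/2$ gives $\tilde U_i(q_i-r)\ge s+\gamma r/2$. Both cases contradict the definition of $l_i$, and the claim follows.

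Let $Y$ be the auxiliary system with $N$ particles and potentials $V_i$. We start it from $\varpi(\cdot|\OO)$, where
\[
\OO=\{y\in W_N:\ y_i>l_i\vee q_{i-k}\text{ for all }i\}.
\]

\smallskip\noindent\emph{Step 2: concentration.} Put $V_*=V-U+(|x|-R')_+$. For $R'$ large, Step 1 gives $V_i\ge V_*$ on $[l_i,\infty)$ for all $i$. The equilibrium measure of $V_*$ is $\mu$. By the LDP, for each $\e'>0$ there is $c'>0$ such that, for large $N$,
\[
\varpi\big(\OO\cap\{d(\mu_y,\mu)>\e'\}\big)\le\exp\big(-\kappa N(\mathcal E_{V_*}(\mu)+2c')\big).
\]
On the other hand, $\OO$ contains the cube $\prod_i[q_i,q_i+N^{-2}]$. On this cube, $V_i(y_i)=V_*(y_i)+o(1)$. Since $\mu$ has a bounded density, we also have $|y_i-y_j|\ge|i-j|/CN$ there, so the logarithmic energy converges to that of $\mu$. Thus $\varpi(\OO)\ge\exp(-\kappa N(\mathcal E_{V_*}(\mu)+o(1)))$, and
\begin{equation}\label{concentr}
\varpi\big(d(\mu_y,\mu)>\e'\,\big|\,\OO\big)\le e^{-c'\kappa N}.
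\end{equation}

\smallskip\noindent\emph{Step 3: $Y$ stays in $\OO$.} We estimate the quantity $\vartheta$ of Lemma \ref{exit}. If $y_i\le q_{i-k}+1/N$, then $d(\mu_y,\mu)>\e/4$ for large $N$, and \eqref{concentr} applies. It remains to consider the sets
\[
E_i=\{y\in\OO:\ y_i\le l_i+1/N,\ d(\mu_y,\mu)\le\e'\}.
\]

Fix a small $r'>0$. Given $y\in E_i$ and $u\in J=[q_i-r',q_i]$, replace $y_i$ by $u$ and reorder. The new configuration $y'$ satisfies $y'\ge y$, so it belongs to $\OO$. Only coordinates with labels $j\ge i$ can change, and they do so within $(-\infty,q_j]$. There, $V_j(x)$ equals $V(x)-\gamma x$ up to a constant. Therefore
\[
\frac1\kappa\log\frac{\varpi(y')}{\varpi(y)}=V(y_i)-V(u)+\gamma(u-y_i)+\frac2N\sum_{j\ne i}\log\frac{|u-y_j|}{|y_i-y_j|}.
\]
Average over $u\in J$, and replace $|y_i-y_j|$ by the larger quantity $|y_i-y_j|+r'$. The function
\[
v\longmapsto\frac1{r'}\int_J\log|u-v|\,du-\log(|y_i-v|+r')
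\]
has supremum and total variation at most $C(r')$. So the empirical measure may be replaced by $\mu$, with an error at most $C(r')(\e'+1/N)$. The resulting expression tends to $\tilde U_i(y_i)-\tilde U_i(q_i)$ as $r'\to0$, uniformly in $i$ and $y_i$, and this quantity is $s+2\eta+o(1)$.

Choosing $r'$ and then $\e'$ small, we find that the average is at least $s+3\eta/2$ for large $N$. The map $(y,u)\mapsto(y',y_i)$ is at most $N$-to-one, and $y_i$ ranges over an interval of length $1/N$. Jensen's inequality thus gives
\[
r'\,e^{\kappa(s+3\eta/2)}\,\varpi(E_i)\le\varpi(\OO).
\]
With \eqref{concentr}, we get $\vartheta\le CNe^{-\kappa(s+3\eta/2)}$. By Lemma \ref{exit}, $Y$ stays in $\OO$ until time $e^{\kappa(s+\eta)}$ with probability tending to one.

\smallskip\noindent\emph{Step 4: comparison.} Drive $Y_i$ and $\lambda_{i+k}$ by the same Brownian motion, for $i\le N-k$. Both initial empirical measures converge to $\mu$ for $d$. So $Y_i(0)\le\lambda_{i+k}(0)$ for all these $i$, with probability tending to one.

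Apart from the interaction among these $N-k$ particles, the drift of $Y_i$ is at most $-\frac12V'(Y_i)+\frac\gamma2$, since its remaining neighbours push it to the left. Until $\tau_R$, the corresponding drift of $\lambda_{i+k}$ is at least
\[
-\frac12V'(\lambda_{i+k})+\frac k{2RN}\ge-\frac12V'(\lambda_{i+k})+\frac\gamma2 .
\]
Lemma \ref{comp} gives $\lambda_{i+k}\ge Y_i>q_{i-k}$ until $e^{\kappa(s+\eta)}\wedge\tau_R$. Hence $F_{\mu_N(t)}\le F_\mu+(2k+1)/N\le F_\mu+\e$. \hfill$\Box$

\subsection{Proof of Theorem \ref{main}}

Start from a point of $[-R,R]^N$, and let $f$ be the density of $\lambda(1)$ with respect to $\pi$. By Lemma \ref{smooth}, $f$ is the sum of a function bounded by $e^{CN^2}$ and a function of $L^1$ norm at most $1/10$. The first part converges in $L^2$ at rate $\gap_N$. Therefore
\begin{equation}\label{mix}
t_N(R)\le1+CN^2/\gap_N .
\end{equation}

Suppose that $\Delta>0$, and let $0<s<\Delta$. Proposition \ref{threshold} gives an $s$-stable measure $\mu\ne\mu_V$. It is supported in $[-R,R]$ provided $R$ is large, independently of $s$. Start near $\mu$. By Propositions \ref{conf} and \ref{trap}, $\mu_N(e^{\kappa s})$ converges to $\mu$, whereas under $\pi$ the empirical measure converges to $\mu_V$. So $t_N(R)\ge e^{\kappa s}$ for large $N$. Together with \eqref{mix} and Proposition \ref{lower}, this proves the theorem.

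Suppose now that $\Delta=0$. The law of large numbers with $\mu_0=\delta_0$ shows that $\liminf t_N(R)>0$. It remains to check that $\gap_N\le e^{o(N)}$. For $\phi\in C_c^\infty(\R)$, let $\xi$ be the vector field $(\phi(x_i))_i$. Integration by parts gives
\begin{equation}\label{ibp}
\int\xi\cdot\nabla f\,d\pi=-\int f\,\Gamma_\phi\,d\pi,\qquad \Gamma_\phi=\kappa N\,\Sigma(\mu_x,\phi)+\Big(1-\frac\beta2\Big)\sum_i\phi'(x_i).
\end{equation}
Take $\phi\ge0$ equal to $1$ near $\supp\mu_V$, and take $f=\sum_ix_i$ minus its mean. The left-hand side is at least $N/2$ for large $N$, and $|\Gamma_\phi|\le CN^2$. So $\Var_\pi(f)\ge1/CN^2$. As $\D(f)=1/\beta$, we obtain $\gap_N\le CN^2$. \hfill$\Box$

\subsection{The crossing of a single barrier}

We will also need a local version of Proposition \ref{trap}. It is the source of property (R2).

\begin{proposition}\label{nocross}
Let $\mu$ be stationary. Let $z<w$ be such that $[z,w]$ is disjoint from $\supp\mu$ and $U_\mu(w)-U_\mu(z)>s\ge0$. There is $\e>0$ such that the following holds with probability tending to one, uniformly in the initial condition. Until time $e^{\kappa s}$, and for as long as $d(\mu_N(t),\mu)\le\e$, no particle which starts in $(-\infty,z]$ reaches $w$.
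\end{proposition}

\noindent{\bf Proof:} Write $U=U_\mu$, and choose $r>0$ such that $[z-r,w+r]$ is disjoint from $\supp\mu$. Let $n$ be the number of particles which start in $(-\infty,z]$. We may assume that $n\ge1$ and $d(\mu_N(0),\mu)\le\e$. Consider the group with labels $n-k+1,\dots,n$, where $k=n\wedge\lceil2\e N\rceil$. We stop when $\lambda_n$ reaches $w$ or when the distance to $\mu$ exceeds $\e$.

Until then, the particles with smaller labels than the group lie in $(-\infty,z-r]$. Those with larger labels push the group to the left. So, on a member of the group at $x\in[z,w]$, the force exerted by the non-members is at most
\[
\int\frac{\mathbf 1_{v\notin(z-r,w+r]}}{x-v}\,\mu_N(t)(dv)\le\int\frac{d\mu(v)}{x-v}+\frac{4\e}r .
\]
Including the potential, its external drift is at most $-\frac12U'(x)+4\e/r$.

Choose $z<z_1<z_2<w$ and $\eta>0$ such that $U(w)\ge\max_{[z_1,z_2]}U+s+3\eta$. On $[z,w]$, put
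\[
\Psi(x)=U(x)-\frac{8\e}r\,x+A(z_1-x)_+,
\]
and extend it to $\R$ so that $\Psi-V$ is Lipschitz. For $A$ large and $\e$ small, both $\Psi(z)$ and $\Psi(w)$ are at least $\max_{[z_1,z_2]}\Psi+s+2\eta$.

Let $Y$ be the auxiliary system of $k$ particles in the potential $\Psi$, started from $\varpi(\cdot|\OO)$ with $\OO=W_k\cap(z,w)^k$. Condition on $k-1$ unlabelled particles, and bound the normalising constant by Jensen's inequality on $[z_1,z_2]$, as in \eqref{tail}. This gives
\[
\vartheta\le\exp\big(-\kappa(s+2\eta)+Ck+o(N)\big),
\]
with $C$ independent of $\e$. For $\e$ small, Lemma \ref{exit} shows that $Y$ stays in $\OO$ until $e^{\kappa s}$ with probability tending to one.

Initially $Y$ lies to the right of the group. Its external drift is at least $-\frac12U'(Y_i)+4\e/r$, and $U'$ is Lipschitz on $[z,w]$. Lemma \ref{comp} then gives $\lambda_n\le Y_k<w$. \hfill$\Box$

\section{The limit on exponential time scales}\label{sec:aging}

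In this section we assume \eqref{init}. We fix $S>\Delta$ and take $R$ such that $\PP(\tau_R\le e^{\kappa(S+2)})\to0$. We first show that the spectral measure is nearly stable at a typical time. The argument starts from entropy production, as in \cite{GPV}.

\begin{proposition}\label{typical}
Let $T_N\to\infty$ with $\kappa^{-1}\log T_N\to s\in[0,S]$. Let $\zeta_N$ be uniform on $[1,T_N]$ and independent of the process. Then every limit point of the law of $\mu_N(\zeta_N)$ is carried by $\St_R^s$.
\end{proposition}

\noindent{\bf Proof:} Let $f_t$ be the density of $\lambda(t)$ with respect to $\pi$. By Lemma \ref{smooth} and the entropy production inequality, $4\int_1^\infty\D(\sqrt{f_t})\,dt\le CN^2$. The map $f\mapsto\D(\sqrt f)$ is convex. So the law of $\lambda(\zeta_N)$ is $g^2\pi$, with
\[
\D(g)\le CN^2/T_N .
\]

Apply \eqref{ibp} to $f=g^2\,\Sigma(\mu_x,\phi)$. The functions $\Sigma(\mu_x,\phi)$ and $\xi\cdot\nabla\Sigma(\mu_x,\phi)$ are bounded, and $|\xi|\le C\sqrt N$. We obtain
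\[
\E\big[\Sigma(\mu_N(\zeta_N),\phi)^2\big]\le C/N+C/\sqrt{T_N}.
\]
Hence every limit point is carried by $\St_R$. This settles the case $s=0$.

Now let $\mu\in\St_R$ fail to be $s$-stable. It is enough to find a weak neighbourhood of $\mu$ whose probability tends to zero. By symmetry, we may assume that there are $x_0<x<y$ and $\e>0$ with $x\in\supp\mu$ and
\[
U_\mu(y)\le U_\mu(x)-2\e,\qquad \max_{[x_0,y]}U_\mu\le U_\mu(x)+s-2\e .
\]
In particular $s\ge2\e$. We use the cells of Section \ref{sec:lower}, on an interval large enough to contain $[-R,R]$ and $[x_0,y]$ in its interior.

Consider any sequence of inner states with $\mu_a\to\mu$, and apply Lemma \ref{move}(iii) to $[x_0,y]$. There are occupied centres tending to $x$, so $m_N\ge U_\mu(x)-o(1)$ by Lemma \ref{move}(ii). Take a particle at an occupied centre where $m_N$ is attained, and move it cell by cell to the cell of $y_N$. This gives states $a=a^0,\dots,a^m$, with $m\le L$ and $|a^j-a^{j-1}|=\delta$. By Lemma \ref{move}(i), for large $N$,
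\[
p(a^j)\ge e^{-\kappa(s-\e)}p(a)\quad\text{for all }j,\qquad p(a^m)\ge e^{\kappa\e}p(a).
\]
The sequence was arbitrary. So, for large $N$, such a chain exists for every inner state with $\mu_a$ in some fixed neighbourhood of $\mu$.

For these states, Lemma \ref{local} and the bound $p(a^m)g_{a^m}^2\le1$ give
\begin{align*}
\int_{C_a}g^2d\pi&\le e^{o(N)}\D(g)+2p(a)g_{a^m}^2+2p(a)(g_a-g_{a^m})^2\\
&\le2e^{-\kappa\e}+e^{\kappa(s-\e)+o(N)}\D(g)\le e^{-\kappa\e+o(N)} .
\end{align*}
There are only $e^{o(N)}$ states, and those which are not inner have total probability $o(1)$. This completes the proof. \hfill$\Box$\smallskip

\noindent{\bf Proof of Theorem \ref{aging}:} Let $\e>0$, and take $\eta\in(0,1]$ from Proposition \ref{trap}. Combine that proposition with Proposition \ref{typical}, using the Markov property at time $\zeta_N$ and the compactness of $\St_R^s$. We obtain the following statement.
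\begin{itemize}
\item[$(*)$] Let $T_N\to\infty$ with $\kappa^{-1}\log T_N\to s\in[0,S]$. With probability tending to one, there is $\mu\in\St_R^s$ such that $d(\mu_N(t),\mu)\le\e$ for all $t\in[T_N,e^{\kappa(s+\eta)}]$.
\end{itemize}

\smallskip\noindent\emph{The long-time limit of $\mu_t$.} Let $t_n\le t_n'$ tend to infinity. Choose $n=n(N)\to\infty$ so slowly that $t_n'\le N$ and that the law of large numbers remains valid on $[0,t_n']$. By $(*)$ with $s=0$, the measures $\mu_{t_n}$ and $\mu_{t_n'}$ are eventually within $2\e$ of a common element of $\St_R$, in the L\'evy distance. Hence $(\mu_t)$ is Cauchy as $t\to\infty$, and its limit $\mu_\infty$ belongs to $\St_R$.

\smallskip\noindent\emph{Tightness.} Decreasing $T_N$ only strengthens the conclusion of the theorem. So we may assume that $T_N\le N$ and that $\mu_N(T_N)\to\mu_\infty$ in probability. Put
\[
\nu_s^N=\mu_N(T_N\vee e^{\kappa s}),\qquad 0\le s\le S .
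\]
Apply $(*)$ at the finitely many values $s=0,\eta,2\eta,\dots$. With probability tending to one, $d(\nu_s^N,\nu_{s'}^N)\le4\e$ whenever $|s-s'|\le\eta$. Thus $\nu^N$ is tight in the space of weakly continuous paths.

Let $\nu$ be a limit in law. Then $\nu_0=\mu_\infty$. By $(*)$ and Lemma \ref{reg}(iii), almost surely $\nu_s\in\St_R^s$ for all $s$, which is (R1). By Lemma \ref{reg}(i), uniform weak convergence to such a path implies uniform convergence for $d$.

\smallskip\noindent\emph{Property (R2).} By symmetry we only treat the case $z<w$. Fix rational numbers $z'<w'$ and $\bar s>0$. Consider the measures $\mu\in\St_R$ to which Proposition \ref{nocross} applies with these parameters. They are covered by countably many of the open balls $\{d(\cdot,\mu)<\e\}$ which that proposition provides.

Fix one of these balls and rationals $0<s_1<s_2<\bar s\wedge S$, and use the Markov property at time $e^{\kappa s_1}$. We find that, almost surely, if $\nu$ stays in the ball during $[s_1,s_2]$, then
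\begin{equation}\label{flux}
F_{\nu_{s_2}}(w')\ge F_{\nu_{s_1}}(z').
\end{equation}
This holds simultaneously for all these countably many choices. By continuity, it extends to real $s_1,s_2$.

Now let $s<S$ and $z<w$ be as in (R2). Choose rationals $z<z'<w'<w$ and $\bar s$ such that $s<\bar s<U_{\nu_s}(w')-U_{\nu_s}(z')$. Then $\nu_s$ lies in one of the corresponding balls, and $\nu$ stays there for a while. For $s'>s$ close to $s$, \eqref{flux} gives
\[
F_{\nu_{s'}}(w)\ge F_{\nu_{s'}}(w')\ge F_{\nu_s}(z')=F_{\nu_s}(w).
\]
This is (R2).

\smallskip\noindent\emph{Conclusion.} By Proposition \ref{threshold}, $\nu_s=\mu_V$ for $s\in[\Delta,S]$. Extended by this constant, $\nu$ is almost surely a relaxation curve starting at $\mu_\infty$. By Proposition \ref{unique} there is only one such curve. So $\nu$ is deterministic, and the whole sequence converges in probability.

Finally, if $\mu_0$ is stationary, Proposition \ref{trap} shows that $\mu_t=\mu_0$ for all $t$. Every stationary measure therefore occurs as $\mu_\infty$. \hfill$\Box$\smallskip

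\noindent{\bf Proof of Corollary \ref{cor}:} The possible limits $\mu_\infty$ are exactly the stationary measures. So the first assertion is the case $s=0$ of Proposition \ref{threshold}.

If $\mu_0$ is $s$-stable, then $\mu_N(e^{\kappa s})\to\mu_0$ by Propositions \ref{conf} and \ref{trap}. If it is not, then $s>0$, and the limit $\nu_s$ differs from $\mu_0$ by (R1). \hfill$\Box$

\section{Polynomial potentials}\label{sec:poly}

Let $V$ be a polynomial. The function $Q_{\mu_V}$ of Lemma \ref{reg} is then a nonzero polynomial, so $U_V$ is not constant on any gap of the support. Hence $\Delta>0$ when the support is disconnected. When the support is $[a,b]$, we have
\[
U_V'(x)=M(x)\,\sigma(x)\quad\text{for }x\notin[a,b],
\]
where $\sigma(x)=\sqrt{(x-a)(x-b)}$ has the sign of $x-b$. Thus $\Delta=0$ if and only if $M\ge0$ on $\R$.

To prove Theorem \ref{fast}, we follow a linear statistic along a monotone coupling, as in \cite{Wi}. The statistic is found by inverting the operator
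\[
\Xi_\nu h(x)=\frac12V'(x)h(x)-\int\frac{h(x)-h(y)}{x-y}\,d\nu(y),
\]
which is familiar from the study of fluctuations \cite{J}.

\begin{lemma}\label{weight}
Under the assumptions of Theorem \ref{fast}, there is a smooth function $h>0$, equal to $1$ outside a compact set, such that $\inf_\R(\Xi_{\mu_V}h)'>0$.
\end{lemma}

\noindent{\bf Proof:} Put $m=(a+b)/2$, and take $h=1/M$ on $[a-1,b+1]$. Then $h\mu_V$ is a multiple of a semicircle law, with Cauchy transform $\mathcal G(x)=\frac12(x-m-\sigma(x))$ outside $[a,b]$. We get $\Xi_{\mu_V}h=\frac12U_V'h+\mathcal G$ outside $[a,b]$, and $\Xi_{\mu_V}h=\frac12(x-m)$ on $[a-1,b+1]$.

Choose a smooth function $\Phi$ with $\inf\Phi'>0$, equal to $\frac12(x-m)$ on $[a-1,b+1]$ and to $\frac12U_V'+\mathcal G$ for large $|x|$. Outside $[a,b]$, put $h=2(\Phi-\mathcal G)/U_V'$. This agrees with $1/M$ near $[a,b]$, and $\Xi_{\mu_V}h=\Phi$ on $\R$. The function $\Phi-\mathcal G$ vanishes at $a$ and $b$, and increases on each of the two outer half-lines. It therefore has the sign of $U_V'$, and $h>0$. \hfill$\Box$\smallskip

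\noindent{\bf Proof of Theorem \ref{fast}:} Put $\Theta(x)=\sum_i\int_0^{x_i}h$, and let $\mathcal L$ be the generator of \eqref{sde}. For $x\le y$ and $\nu=\frac12(\mu_x+\mu_y)$, a direct computation gives
\[
\mathcal L\Theta(y)-\mathcal L\Theta(x)=-\sum_i\int_{x_i}^{y_i}\big[(\Xi_\nu h)'(u)+O(1/N)\big]du .
\]
The function $(\Xi_\nu h)'$ converges uniformly to $(\Xi_{\mu_V}h)'$ as $\nu\to\mu_V$ weakly. So there are $\e,c>0$ such that, for large $N$,
\begin{equation}\label{drift}
\mathcal L\Theta(y)-\mathcal L\Theta(x)\le-c\,\big(\Theta(y)-\Theta(x)\big)
\end{equation}
whenever $x\le y$ and both $\mu_x$ and $\mu_y$ are within L\'evy distance $\e$ of $\mu_V$.

We next show that this neighbourhood is reached in a bounded time from any starting point. In the proof of Proposition \ref{conf}, replace $b$ by $b(t)=b_0+1/t$. Since $V'$ grows at least cubically, for $b_0$ large we have $V'(b(t)+z)\ge V'(z)+2t^{-2}$ whenever $|z|\le A$. The comparison is still valid, and the order holds for small $t$ whatever $\lambda(0)$ is. Thus there is $R$ such that $\lambda(1)\in[-R,R]^N$ with probability tending to one, uniformly in $\lambda(0)$.

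Since $\Delta=0$, Theorem \ref{aging} implies that $\mu_t\to\mu_V$ uniformly over the measures $\mu_0$ supported in $[-R,R]$. Indeed, otherwise the law of large numbers and a diagonal extraction would produce initial conditions satisfying \eqref{init}, and times $T_N\to\infty$, at which $\mu_N(T_N)$ does not approach $\mu_V$. Using the law of large numbers once more, we find $T_0$ with the following property. For every fixed $T$, with probability tending to one uniformly in $\lambda(0)$, the measure $\mu_N(t)$ is within L\'evy distance $\e$ of $\mu_V$ throughout $[T_0,T]$.

Let $X\le Y$ be solutions started at $x\le y$ and driven by the same Brownian motions. The interactions cancel in $\|Y-X\|_1=\sum_i(Y_i-X_i)$, so that
\[
\|Y(t)-X(t)\|_1\le e^{Kt/2}\|y-x\|_1 .
\]
Moreover, $\Theta(Y)-\Theta(X)$ is comparable to $\|Y-X\|_1$. By \eqref{drift}, from time $T_0$ until one of the two systems leaves the neighbourhood, $e^{ct}(\Theta(Y)-\Theta(X))$ is a nonnegative supermartingale. Therefore
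\[
\E\|Y(T)-X(T)\|_1\le\big(Ce^{KT_0/2-c(T-T_0)}+o(1)\,e^{KT/2}\big)\|y-x\|_1 .
\]
Fix $T$ so that the prefactor is at most $1/2$ for large $N$.

Two arbitrary points $x,y$ can be compared through $x\vee y$. Hence $P_T$ contracts the $\ell^1$-Lipschitz seminorm by a factor $1/2$. For Lipschitz $f$ we get $\Var_\pi(P_{nT}f)\le C_{N,f}\,4^{-n}$, and the spectral theorem gives $\gap_N\ge(\log2)/T$.

Finally, start from a bounded configuration. After a time $C\log N$, the process can be coupled with a sample of $\pi$ at expected $\ell^1$ distance at most $1/N$. By Lemma \ref{smooth} and Pinsker's inequality, the total variation distance is $o(1)$ one unit of time later. \hfill$\Box$\smallskip

We end with the quartic potential $V=x^4/4+cx^2/2$. For $c\ge-2$, the support is $[-b,b]$, where $3b^4+4cb^2=16$, and $M(x)=x^2+4/b^2-b^2/4$. This polynomial is positive on $\R$ exactly when $c>-2$, and it equals $x^2$ when $c=-2$.

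For $c<-2$, the support is $\{|x^2+c|\le2\}$ and $Q_{\mu_V}(x)=\frac14x^2((x^2+c)^2-4)$. The only local maximum of $U_V$ outside the support is at $0$. Hence
\[
\Delta=\int_0^{\sqrt{-c-2}}x\sqrt{(x^2+c)^2-4}\,dx=\frac12\int_2^{|c|}\sqrt{z^2-4}\,dz .
\]

\begin{thebibliography}{BDLL}

\bibitem[AD]{AD} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43, 1978.

\bibitem[AGZ]{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An introduction to random matrices}. Cambridge University Press, 2010.

\bibitem[BAG]{BAG} G. Ben Arous and A. Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.

\bibitem[BCL]{BCL} J. Boursier, D. Chafa\"\i\ and C. Labb\'e. Universal cutoff for Dyson Ornstein Uhlenbeck process. \emph{Probab. Theory Related Fields} 185, 2023.

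\bibitem[BDG]{BDG} G. Ben Arous, A. Dembo and A. Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.

\bibitem[BDLL]{BDLL} C. Bertucci, M. Debbah, J.-M. Lasry and P.-L. Lions. A spectral dominance approach to large random matrices. \emph{J. Math. Pures Appl.} 164, 2022.

\bibitem[BG]{BG} G. Borot and A. Guionnet. Asymptotic expansion of $\beta$ matrix models in the one-cut regime. \emph{Comm. Math. Phys.} 317, 2013.

\bibitem[BGL]{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem[BL]{BL} S. G. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10, 2000.

\bibitem[BO]{BO} R. J. Berman and M. \"Onnheim. Propagation of chaos for a class of first order models with singular mean field interactions. \emph{SIAM J. Math. Anal.} 51, 2019.

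\bibitem[BS]{BS} P. Biane and R. Speicher. Free diffusions, free entropy and free Fisher information. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37, 2001.

\bibitem[CDG]{CDG} N. A. Cook, R. Ducatez and A. Guionnet. Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

\bibitem[ChL]{ChL} D. Chafa\"\i\ and J. Lehec. On Poincar\'e and logarithmic Sobolev inequalities for a class of singular Gibbs measures. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2256, Springer, 2020.

\bibitem[CL]{CL} E. C\'epa and D. L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107, 1997.

\bibitem[Da]{Da} F. David. Phases of the large-$N$ matrix model and non-perturbative effects in 2d gravity. \emph{Nuclear Phys. B} 348, 1991.

\bibitem[DGM]{DGM} C. Donati-Martin, B. Groux and M. Ma\"\i da. Convergence to equilibrium in the free Fokker--Planck equation with a double-well potential. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54, 2018.

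\bibitem[DKM]{DKM} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin. New results on the equilibrium measure for logarithmic potentials in the presence of an external field. \emph{J. Approx. Theory} 95, 1998.

\bibitem[DM]{DM} C. Donati-Martin and M. Ma\"\i da. Large deviations for the largest eigenvalue of an Hermitian Brownian motion. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 9, 2012.

\bibitem[Dy]{Dy} F. J. Dyson. A Brownian-motion model for the eigenvalues of a random matrix. \emph{J. Math. Phys.} 3, 1962.

\bibitem[FW]{FW} M. I. Freidlin and A. D. Wentzell. \emph{Random perturbations of dynamical systems}. Third edition, Springer, 2012.

\bibitem[GHR]{GHR} A. Guionnet, J. Husson and J. Reker. Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices. arXiv:2610.25353.

\bibitem[GLM]{GLM} A. Guillin, P. Le Bris and P. Monmarch\'e. On systems of particles in singular repulsive interaction in dimension one: log and Riesz gas. \emph{J. \'Ec. polytech. Math.} 10, 2023.

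\bibitem[GPV]{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.

\bibitem[HKS]{HKS} R. Holley, S. Kusuoka and D. Stroock. Asymptotics of the spectral gap with applications to the theory of simulated annealing. \emph{J. Funct. Anal.} 83, 1989.

\bibitem[HS]{HS} R. Holley and D. Stroock. Simulated annealing via Sobolev inequalities. \emph{Comm. Math. Phys.} 115, 1988.

\bibitem[J]{J} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.

\bibitem[KR]{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.

\bibitem[LLX]{LLX} S. Li, X.-D. Li and Y.-X. Xie. On the law of large numbers for the empirical measure process of generalized Dyson Brownian motion. \emph{J. Stat. Phys.} 181, 2020.

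\bibitem[Mu]{Mu} K. Murota. \emph{Discrete convex analysis}. SIAM, 2003.

\bibitem[RS]{RS} L. C. G. Rogers and Z. Shi. Interacting Brownian particles and the Wigner law. \emph{Probab. Theory Related Fields} 95, 1993.

\bibitem[ST]{ST} E. B. Saff and V. Totik. \emph{Logarithmic potentials with external fields}. Springer, 1997.

\bibitem[Wa]{Wa} F.-Y. Wang. \emph{Harnack inequalities for stochastic partial differential equations}. Springer, 2013.

\bibitem[Wi]{Wi} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

\end{thebibliography}

\end{document}
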